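\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Le}{\mathrm{Le}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title[Propagation of Flames with Arbitrary Lewis Number]{Propagation of Flames with Arbitrary Lewis Number in Inhomogeneous Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thermo-diffusive system $T_t=\Delta T+Yf$, $Y_t=\Le^{-1}\Delta Y-Yf$ on $\bbR^d$, with reaction rate $f=f(t,x,T)$. It has no comparison principle when the Lewis number $\Le$ differs from $1$. We prove that for Arrhenius and power-law kinetics, every large enough spark produces a flame that spreads with positive speed and consumes all the fuel. This holds for every Lewis number, in every dimension, and without symmetry or smallness assumptions. It extends to bounded measurable diffusivities and to incompressible flows of any amplitude with bounded stream functions.

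For $\Le<1$ we also find the critical behavior of the rate at low temperatures. A lower bound $f\ge \exp(-T^{-\gamma})$ guarantees propagation with positive speed when $\gamma<(1-\Le)^{-1}$, and does not when $\gamma>(1-\Le)^{-1}$. The positive result rests on showing that reaction ahead of the flame is too sparse to remove the fuel before the heat arrives. The negative one comes from a medium in which sparse reaction does exactly that.
\end{abstract}

\maketitle

\section{Introduction and Motivation}\label{S1}

A premixed flame with one deficient reactant is commonly described by the {\it thermo-diffusive system}
\beq\label{1.1}
T_t=\Delta T+Yf(t,x,T),\qquad Y_t=\Le^{-1}\Delta Y-Yf(t,x,T)
\eeq
on $(0,\infty)\times\bbR^d$. Here $T\ge0$ is the temperature, $Y\in[0,1]$ is the concentration of fuel, and the {\it Lewis number} $\Le>0$ is the ratio of their diffusivities. Fresh gas is the state $(T,Y)=(0,1)$ and burnt gas is $(1,0)$. The basic rates are the {\it Arrhenius law} $f=e^{-E/T}$ and the {\it power law} $f=T^p$, for which \eqref{1.1} also models isothermal autocatalysis.

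We call initial data $(T_0,Y_0)$ {\it spark-like} if $T_0$ and $1-Y_0$ are bounded and compactly supported, with $0\le Y_0\le1\le T_0+Y_0$. The usual choices $Y_0\equiv1$ and $Y_0=1-T_0$ are both allowed. Our subject is the first question one can ask about such data: {\it does a large spark produce a flame that invades the fresh gas with positive speed?}

If $\Le=1$ and $T_0+Y_0\equiv1$, then \eqref{1.1} is a scalar equation for $T$. The answer is then positive by the classical work of Kanel' \cite{Kan} and Aronson, Weinberger \cite{AW}. For scalar ignition reactions in general inhomogeneous media, Zlato\v s \cite{Zla} proved much more. In dimensions $d\le3$ the zone separating fresh from burnt gas has bounded width, uniformly in the medium, while this can fail for $d\ge4$. All these results rely on the comparison principle.

When $\Le\ne1$ this principle is lost, and the theory is far less complete. Planar traveling waves were constructed by Berestycki, Nicolaenko, Scheurer \cite{BNS}, Marion \cite{Mar}, and Billingham, Needham \cite{BN}. Global existence and upper bounds on $T$ were obtained by Martin, Pierre \cite{MP}, Collet, Xin \cite{CX}, and Herrero, Lacey, Vel\'azquez \cite{HLV}. Bounds uniform in time are due to La, Roquejoffre, Ryzhik \cite{LRR}, for rates that behave linearly at $T=0$, and Wang \cite{Wang} recently enlarged the admissible growth at infinity. Propagation has been studied for KPP-type rates, which also behave linearly at $T=0$ and allow one to linearize about the fresh state. We refer to Berestycki, Hamel, Kiselev, Ryzhik \cite{BHKR}, Chen, Qi \cite{CQ}, and Hamel, Ryzhik \cite{HR}. Linearization gives nothing for the Arrhenius law or for $T^p$ with $p>1$.

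One case is elementary. If $\Le\ge1$, comparing the two heat kernels as in \cite{MP} yields $T\ge\Le^{-d/2}(1-Y)$. Then $T$ is a super-solution of a scalar equation, and it spreads. For $\Le<1$ the kernel comparison goes the other way. This is the regime of lean hydrogen mixtures, in which planar flames can break up into cells \cite{Siv}. Fuel now diffuses faster than heat, so the gas ahead of a flame may lose its fuel while it is still cold. We know of no earlier lower bound on the spreading speed for Arrhenius rates in this regime, or for higher order autocatalysis in several dimensions.

We answer the question for these rates, and we find how degenerate a rate may be before the answer changes. Let
\[
\gamma_*:=\begin{cases}(1-\Le)^{-1}&\Le<1,\\ \infty&\Le\ge1.\end{cases}
\]

\begin{theorem}\label{T.1.1}
Let $d\ge1$ and $\Le>0$.

(i) Let $\alpha\exp(-ET^{-\gamma})\le f(t,x,T)\le K$ for some $\alpha,E,K>0$ and $\gamma\in(0,\gamma_*)$. There is $c>0$, and for each $\theta>0$ there is $R<\infty$, such that each solution of \eqref{1.1} with spark-like data satisfying $T_0\ge\theta$ on a ball of radius $R$ obeys
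\beq\label{1.2}
\lim_{t\to\infty}\ \sup_{|x|\le ct}\big(|T(t,x)-1|+Y(t,x)\big)=0 .
\eeq
The constants $c,R$ depend on $f$ only through $\alpha,E,\gamma$.

(ii) Let $\gamma>\gamma_*$. For any spark-like data with $T_0\not\equiv0$, there is a bounded rate $f$ with $f(t,x,T)\ge\exp(-T^{-\gamma})$ and $f(t,x,0)=0$ such that for every $c>0$,
\beq\label{1.3}
\liminf_{t\to\infty}\inf_{|x|\le ct}T(t,x)=0\qquad\text{and}\qquad \limsup_{t\to\infty}\sup_{|x|\le ct}Y(t,x)>0 .
\eeq
\end{theorem}

{\it Remarks.} 1. Since $\gamma_*>1$, part (i) covers the Arrhenius law for {\it every} Lewis number.
\smallskip

2. The power law satisfies the lower bound in (i) with $\gamma=1$. If $\Le\le1$, then $T$ is bounded by \eqref{7.1} below, so (i) applies after a cut-off of $f$. For $\Le>1$ see Remark 3 after Theorem \ref{T.2.1}.
\smallskip

3. Part (ii) shows that for $\Le<1$, {\it increasing} the reaction rate can destroy propagation with positive speed. It also shows that no lower bound on $f$ by an ignition reaction can replace the one in (i), however small the ignition temperature.
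\smallskip

The strategy of the proof resembles that of \cite{Zla}. There one follows two fronts, the bulk of the flame and the leading edge formed by small values of the solution. If the second is far ahead of the first, the reaction between them must be {\it sparse}, in the sense that its Newtonian potential is bounded, because otherwise it would have ignited the gas. An estimate along Brownian paths then shows that sparse reaction cannot carry the leading edge away when $d\le3$. A counter-example shows that it can when $d\ge4$.

Our leading edge is the front of fuel depletion. The argument in \cite{Zla} needs solutions that increase in time, which we do not have. We work with a heat potential of the past reaction. As long as the flame has not reached a point, this potential must be small there on every large scale. We then show that such sparse reaction cannot have removed much fuel. Hence the flame always arrives in fresh gas, and it restarts on a scale that does not depend on its history.

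The exponent $\gamma_*$ has a simple heuristic explanation. Reaction that took place a time $s$ ago, at distance $\xi\sqrt s$, contributes in proportion to $e^{-\xi^2/4}$ to $T$ and to $e^{-\Le\,\xi^2/4}$ to $1-Y$. Suppose that it occurs with density $\delta$ on each of $N$ scales, and that $e^{-\xi^2/4}=1/N$. Then $T$ is of order $\delta$, while $1-Y$ is of order $\delta N^{1-\Le}$. Gas at temperature $\delta$ burns in time $\exp(\delta^{-\gamma})$, so about $N=\delta^{-\gamma}$ scales are available. The loss of fuel is therefore small precisely when $\gamma(1-\Le)<1$.

Several questions remain open. We do not treat $\gamma=\gamma_*$, and we do not prove that an asymptotic speed exists. The rate in (ii) depends on time and is not uniformly Lipschitz in $T$, so it does not decide the case of time-independent ignition rates with $\Le<1$.

\section{The General Setting and the Main Result}\label{S2}

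The proof of Theorem \ref{T.1.1}(i) uses only basic properties of heat kernels. We will therefore consider the more general system
\beq\label{2.1}
T_t=\nabla\cdot(A\nabla T)+Yf(t,x,T),\qquad Y_t=\nabla\cdot(B\nabla Y)-Yf(t,x,T).
\eeq
The matrices $A(t,x)$ and $B(t,x)$ are measurable, bounded, and uniformly elliptic. They need not be symmetric.

Let $\Gamma_A(t,x;s,y)$ and $\Gamma_B(t,x;s,y)$ be the fundamental solutions of the two linear equations, and let
\[
g_a(s,y):=s^{-d/2}e^{-|y|^2/(4as)} .
\]
We use the following classical facts (see Aronson \cite{Aro}, and also Osada \cite{Osa}). Both kernels satisfy the Chapman-Kolmogorov identity and have integral $1$ in $x$ as well as in $y$. There are $0<a\le b$, $\Lambda\ge1$, and $\beta>0$, depending only on $d$ and the ellipticity bounds, such that
\beq\label{2.2}
\Gamma_A\ge\Lambda^{-1}g_a,\qquad \Gamma_B\ge\Lambda^{-1}g_{1/\Lambda},\qquad \Gamma_A,\Gamma_B\le\Lambda g_b ,
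\eeq
with all the Gaussians evaluated at $(t-s,x-y)$, and
\beq\label{2.3}
|\Gamma_A(t,x;s,y)-\Gamma_A(t,x;s,y')|\le\Lambda\Big(\frac{|y-y'|}{\sqrt{t-s}}\Big)^\beta\big[g_\Lambda(t-s,x-y)+g_\Lambda(t-s,x-y')\big].
\eeq
The last bound is the Nash-Moser H\"older estimate combined with the Gaussian upper bound. For \eqref{1.1} one can take $a=1$ and $b=\max\{1,\Le^{-1}\}$.

\medskip
{\it Hypothesis (H): The bounds \eqref{2.2} and \eqref{2.3} hold. The rate $f$ is measurable, and
\[
f(t,x,T)\ge f_0(T):=\alpha\exp(-ET^{-\gamma})
\]
for some $\alpha,E,\gamma>0$ with $\gamma(b-a)<b$. The initial data are bounded and satisfy $0\le Y_0\le1\le T_0+Y_0$.}
\medskip

The condition on $\gamma$ always holds when $\gamma\le1$, and for \eqref{1.1} it reads $\gamma<\gamma_*$.

By a {\it solution} we mean a pair $T\ge0$, $Y\in[0,1]$ that is defined for all $t\ge0$ and satisfies the Duhamel formulas for \eqref{2.1}, with $T$ and $Yf$ bounded on bounded time intervals. It exists and is unique if, for instance, $f$ is Lipschitz in $T$ uniformly in $(t,x)$ and $f(t,x,0)=0$. We write $Z:=1-Y$ and let
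\[
H(t,x):=\int_{\bbR^d}\Gamma_A(t,x;0,y)\big(T_0(y)+Y_0(y)-1\big)\,dy\ \ge0 .
\]
This is the contribution of the initial excess of enthalpy. It vanishes if $T_0+Y_0\equiv1$, and it tends to $0$ uniformly for spark-like data.

Throughout Sections \ref{S2}--\ref{S6}, the letters $C$ and $c$ denote positive constants that depend only on $d$ and the constants in (H), unless we say otherwise.

\begin{theorem}\label{T.2.1}
Assume (H). There is $c_0>0$, and for each $\eps\in(0,\frac12]$ there are $R_\eps,C_\eps<\infty$, such that the following holds. Let $(T,Y)$ solve \eqref{2.1} and let
\beq\label{2.4}
\frac1{|B_{R_\eps}|}\int_{B_{R_\eps}(x_0)}(T+Z)(t_0,y)\,dy\ge\eps
\eeq
for some $t_0\ge0$ and $x_0\in\bbR^d$. Put $S:=t-t_0-c_0^{-1}|x-x_0|$.

(i) We have $Y(t,x)\le C_\eps e^{-cS}$ whenever $S\ge0$.

(ii) If also $f\le K$, then
\[
|T(t,x)-1-H(t,x)|\le C(\log S)^{-c}\qquad\text{whenever $S\ge C_\eps$},
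\]
and $T\le\|T_0\|_\infty+C$. The last bound holds even without \eqref{2.4}. Here $C$ and $C_\eps$ may also depend on $K$.
\end{theorem}

{\it Remarks.} 1. The constants depend neither on the particular medium nor on the solution. Once the gas near a point is $\eps$-far from fresh in the sense of \eqref{2.4}, it is burnt within a time that depends only on $\eps$. This is a counterpart of the bounded width in \cite{Zla}, measured in time and with local averages in place of point values.
\smallskip

2. Let $A=I+\Psi$ and $B=\Le^{-1}I+\Psi$, with $\Psi(t,x)$ bounded and antisymmetric. Then \eqref{2.1} is \eqref{1.1} with advection by the incompressible flow whose stream matrix is $\Psi$. So Arrhenius flames spread with positive speed in all such flows, for any amplitude and any Lewis number.
\smallskip

3. No upper bound on $f$ is needed in (i). In the first claim of (ii), $K$ enters only through \eqref{6.3}, where it can be replaced by the supremum of $f$ along the solution up to time $t$. For \eqref{1.1} with $f=T^p$, $\Le>1$, and uniformly continuous data, the bound $T=O(\log\log t)$ from \cite{CX} therefore yields \eqref{1.2} as well.
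\smallskip

4. If $f\le KT$ and the data are spark-like, the speed is also finite. Indeed, \eqref{2.2} and the Duhamel formulas give $T+Z\le C'e^{c_1t-|x|}$, with $c_1$ depending also on $K$ and $C'$ also on the data.
\smallskip

Theorem \ref{T.1.1}(i) follows by taking $t_0=0$, $\eps=\min\{\theta,\frac12\}$, and any $c<c_0$.

\bigskip
\noindent{\bf Organization of the Paper}
\smallskip

Section \ref{S3} contains two elementary estimates. The main argument is in Section \ref{S4}, where we bound the effect of reaction ahead of the flame and deduce a Lipschitz bound on arrival times. The two parts of Theorem \ref{T.2.1} are proved in Sections \ref{S5} and \ref{S6}. The counter-example proving Theorem \ref{T.1.1}(ii) is built in Section \ref{S7}, which can be read independently.

\section{Preliminaries}\label{S3}

We assume (H) in Sections \ref{S3}--\ref{S6}. Let
\[
d\nu(s,y):=Yf(s,y,T)\,dy\,ds+Z(0,y)\,dy\,\delta_0(ds)
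\]
be the measure of consumed fuel, in which we count the initially missing fuel as burnt at time $0$. The Duhamel formulas become
\beq\label{3.1}
Z(t,x)=\int_{[0,t]\times\bbR^d}\Gamma_B(t,x;\cdot)\,d\nu,\qquad T(t,x)=H(t,x)+\int_{[0,t]\times\bbR^d}\Gamma_A(t,x;\cdot)\,d\nu .
\eeq
The first lemma is a Carleson-type bound. It is a form of the fact that underlies the parabolic BMO estimates for \eqref{1.1} (compare \cite{LRR,Wang}).

\begin{lemma}\label{L.3.1}
For all $t\ge0$, $x\in\bbR^d$, and $r>0$ we have $\nu\big([t-r^2,t]\times B_r(x)\big)\le Cr^d$.
\end{lemma}

\begin{proof}
By \eqref{2.2} we have $\Gamma_B(t+r^2,x;\cdot)\ge cr^{-d}$ on this cylinder. Now use $Z(t+r^2,x)\le1$ in \eqref{3.1}.
\end{proof}

The second lemma says that warm gas eventually burns.

\begin{lemma}\label{L.3.2}
Let $t\ge h>0$ and $T\ge\delta>0$ on $[t-h,t]\times B_r(x)$. Then, with $k:=f_0(\delta)$,
\[
Y(t,x)\le e^{-kh}+Ce^{-cr\sqrt k}.
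\]
\end{lemma}

\begin{proof}
Since $f_0$ is increasing, on the time interval $[t-h,t]$ we have
\[
Y_t-\nabla\cdot(B\nabla Y)+kY=(k-f)Y\le k\chi_{\bbR^d\setminus B_r(x)}.
\]
The Duhamel formula and \eqref{2.2} now give
\[
Y(t,x)\le e^{-kh}+C\int_0^hke^{-ks}e^{-r^2/(8bs)}\,ds .
\]
It remains to use $\frac{ks}2+\frac{r^2}{8bs}\ge\frac{r\sqrt k}{2\sqrt b}$.
\end{proof}

We say that a ball is {\it burnt} at time $t$ if $Y(t,\cdot)\le\frac12$ on it. For $r>1$ let
\[
\delta(r):=(E/\log r)^{1/\gamma},
\]
so that $f_0(\delta(r))=\alpha/r$. Lemma \ref{L.3.2} yields $r_0\ge3$ such that for $r\ge r_0$ and $t\ge r^2$,
\beq\label{3.2}
T\ge\delta(r)\text{ on }[t-r^2,t]\times B_{2r}(x)\quad\Longrightarrow\quad B_r(x)\text{ is burnt at time }t .
\eeq

\section{Reaction Ahead of the Flame and Arrival Times}\label{S4}

We first define what it means that the flame has not been near a point.

\begin{definition}\label{D.4.1}
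Let $R\ge r_0$. The point $(t,x)$ is {\it $R$-fresh} if $B_R(x')$ is not burnt at time $t-s$ whenever $10R^2\le s\le t$ and $|x'-x|\le s/(10R)$.
\end{definition}

The next lemma is immediate from \eqref{3.2} and this definition, applied with $s=\varrho^2$.

\begin{lemma}\label{L.4.2}
Let $(t,x)$ be $R$-fresh, $\varrho\ge4R$, $2\varrho^2<t$, and $|x'-x|\le\varrho^2/(10R)$. Then the cylinder $[t-2\varrho^2,t-\varrho^2]\times B_{2\varrho}(x')$ contains a point at which $T<\delta(\varrho)$.
\end{lemma}

We now fix several constants. By (H) there is $\kappa\in(0,a/b)$ with $\gamma(1-\kappa)<1$. Pick $a_0\in(0,a)$ and $b_0>b$ with $\kappa b_0<a_0$, and define $b_1>0$ by
\[
\frac1{b_0}=\frac\kappa{a_0}+\frac{1-\kappa}{b_1}.
\]
Then
\beq\label{4.1}
g_{b_0}=g_{a_0}^\kappa\,g_{b_1}^{1-\kappa}.
\eeq
Also pick $M\ge2$ with $(1+M^{-1})a_0\le(1-2M^{-2})a$, and let
\[
\sigma:=\min\Big\{\frac\kappa\gamma,\ \frac1\gamma-(1-\kappa)\Big\}>0 .
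\]

The following estimate is the core of the paper. It says that reaction in the distant past of a fresh point has little effect on either unknown at that point.

\begin{lemma}\label{L.4.3}
Let $R\ge\max\{r_0,M\}$ and let $(t,x)$ be $R$-fresh. Then for each $r\ge4MR$,
\beq\label{4.2}
\int_{[0,t-r^2]\times\bbR^d}g_{b_0}(t-s,x-y)\,d\nu(s,y)\le C(\log r)^{-\sigma}.
\eeq
The constant $C$ does not depend on $R$.
\end{lemma}

\begin{proof}
For $j\ge0$ let $r_j:=2^jr$, $\varrho_j:=r_j/M$, and $n_j:=\log r_j$. Let $\nu_j$ be the restriction of $\nu$ to $\{r_j^2\le t-s<r_{j+1}^2\}$, and put
\[
I_j(a'):=\int g_{a'}(t-s,x-y)\,d\nu_j(s,y).
\]
Only those $j$ with $r_j^2\le t$ matter, and for them Lemma \ref{L.4.2} applies with $\varrho=\varrho_j$. Since $\varrho_j\ge M$, we have $\varrho_j^2\ge r_j$, and hence $\delta(\varrho_j)\le Cn_j^{-1/\gamma}$.

{\it Step 1. The heat potential is small.} Let $(t',y')$ be the point from Lemma \ref{L.4.2} with $\varrho=\varrho_j$ and $x'=x$. If $t-s\ge r_j^2$, then
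\[
(1-2M^{-2})(t-s)\le t'-s\le t-s\qquad\text{and}\qquad |y'-y|^2\le(1+M^{-1})|x-y|^2+C(t-s).
\]
Our choice of $M$ and \eqref{2.2} give $\Gamma_A(t',y';s,y)\ge c\,g_{a_0}(t-s,x-y)$. Since $T(t',y')<\delta(\varrho_j)$ and $H\ge0$, formula \eqref{3.1} yields
\beq\label{4.3}
\sum_{i\ge j}I_i(a_0)\le Cn_j^{-1/\gamma}.
\eeq
It is important that this bounds the sum over all larger scales, and not only its first term.

{\it Step 2. The density of reaction is small.} Let $|x'-x|\le\varrho_j^2/(10R)$, and let $(t',y')$ be the corresponding point from Lemma \ref{L.4.2}. If $r_j^2\le t-s<r_{j+1}^2$ and $y\in B_{\varrho_j}(x')$, then $\Gamma_A(t',y';s,y)\ge cr_j^{-d}$. So \eqref{3.1} gives
\[
\nu_j\big(\bbR\times B_{\varrho_j}(x')\big)\le Cn_j^{-1/\gamma}r_j^d .
\]
For all other $x'$ the left-hand side is at most $Cr_j^d$, by Lemma \ref{L.3.1}. Note that $\varrho_j\ge4\cdot2^jR$, so $\varrho_j^2/(10R)\ge c2^jr_j$. Cover $\bbR^d$ by balls of radius $\varrho_j$ with bounded overlap and sum against the Gaussian. We obtain
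\beq\label{4.4}
I_j(b_1)\le Cn_j^{-1/\gamma}+Ce^{-c4^j}.
\eeq

{\it Step 3. Interpolation.} By \eqref{4.1}, H\"older's inequality, and \eqref{4.4}, the left-hand side of \eqref{4.2} equals
\[
\sum_jI_j(b_0)\le C\sum_jI_j(a_0)^\kappa\,n_j^{-(1-\kappa)/\gamma}+C\sum_jI_j(a_0)^\kappa e^{-c4^j}.
\]
The last sum is at most $Cn_0^{-\kappa/\gamma}$, by \eqref{4.3}. We split the first sum into the groups
\[
G_m:=\{j\,|\,2^mn_0\le n_j<2^{m+1}n_0\},\qquad m\ge0.
\]
The group $G_m$ has at most $C2^mn_0$ elements. By H\"older's inequality and \eqref{4.3}, it contributes at most
\[
\Big(\sum_{j\in G_m}I_j(a_0)\Big)^\kappa\Big(\sum_{j\in G_m}n_j^{-1/\gamma}\Big)^{1-\kappa}\le C(2^mn_0)^{1-\kappa-1/\gamma}.
\]
The exponent is negative, so summation over $m$ proves \eqref{4.2}.
\end{proof}

For $\eps\in(0,\frac12]$ and $R>0$ we define the {\it arrival time}
\beq\label{4.5}
\tau(x):=\inf\Big\{t\ge0\ \Big|\ \frac1{|B_R|}\int_{B_R(x)}(T+Z)(t,y)\,dy\ge\eps\Big\}\in[0,\infty].
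\eeq
The average is continuous in $t$, so the infimum is attained when it is finite. If $B_R(x)$ is burnt at time $t$, then clearly $\tau(x)\le t$.

\begin{theorem}\label{T.4.4}
For each $\eps\in(0,\frac12]$ there are $c_\eps>0$ and $R(\eps)<\infty$ such that the following holds for any $R\ge R(\eps)$. If $\tau(x)<\infty$, then
\beq\label{4.6}
T\ge c_\eps\qquad\text{on }[\tau(x)+R^2,\tau(x)+20R^2]\times B_{4R}(x),
\eeq
and $B_{2R}(x)$ is burnt at time $\tau(x)+5R^2$. Moreover,
\beq\label{4.7}
\tau(y)\le\tau(x)+5R|x-y|+5R^2\qquad\text{for all }x,y\in\bbR^d,
\eeq
and every point $(t,x)$ with $t\le\tau(x)$ is $R$-fresh.
\end{theorem}

\begin{proof}
We prove the first two claims for all $x$ with $\tau(x)<nR^2$, by induction on $n$. There is nothing to prove for $n=0$. Note that the second claim implies
\beq\label{4.8}
\tau(y)\le\tau(x)+5R^2\qquad\text{whenever }|y-x|\le R .
\eeq
Let $t:=\tau(x)<(n+1)R^2$. By the induction hypothesis, \eqref{4.8} holds at all points whose arrival time is at most $t-R^2$.

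{\it Step 1. The point $(t,x)$ is $R$-fresh.} Otherwise there are $s\ge10R^2$ and $x'$ with $|x'-x|\le s/(10R)$ and $\tau(x')\le t-s$. Let $N:=\lceil|x-x'|/R\rceil$, so that $5R^2N<s$. Join $x'$ to $x$ by points $x'=x_0,\dots,x_N=x$, with consecutive distances at most $R$. We obtain successively
\[
\tau(x_i)\le t-s+5R^2i .
\]
Each use of \eqref{4.8} is justified because the right-hand side is less than $t-5R^2$ for $i<N$. For $i=N$ we get $\tau(x)<t$, a contradiction.

{\it Step 2. Proof of \eqref{4.6}.} The average of $T(t,\cdot)$ or that of $Z(t,\cdot)$ over $B_R(x)$ is at least $\eps/2$. In the first case \eqref{4.6} follows from \eqref{2.2}, because $T$ is a non-negative super-solution of its linear equation.

Consider the second case and let $r:=4MR$. If $y'\in B_R(x)$ and $t-s\ge r^2$, then $b_0>b$ gives
\[
\Gamma_B(t,y';s,y)\le Cg_{b_0}(t-s,x-y).
\]
By Step 1 and Lemma \ref{L.4.3}, the times $s\le t-r^2$ contribute at most $C(\log R)^{-\sigma}$ to $Z(t,y')$ in \eqref{3.1}. This is at most $\eps/4$ if $R(\eps)$ is large. So the times $s\in[t-r^2,t]$ contribute at least $\eps/4$ to the average of $Z(t,\cdot)$. For these times,
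\[
\frac1{|B_R|}\int_{B_R(x)}\Gamma_B(t,y';s,y)\,dy'\le CR^{-d}e^{-c|x-y|^2/R^2}.
\]
By Lemma \ref{L.3.1} there is $M_\eps$, independent of $R$, such that the region $|y-x|\ge M_\eps R$ contributes at most $\eps/8$. It follows that
\[
\nu\big([t-r^2,t]\times B_{M_\eps R}(x)\big)\ge c\eps R^d .
\]
Now \eqref{3.1} and \eqref{2.2} yield \eqref{4.6}, with $c_\eps$ independent of $R$.

{\it Step 3. The ball burns.} For $y\in B_{2R}(x)$, Lemma \ref{L.3.2} and \eqref{4.6} give
\[
Y(t+5R^2,y)\le e^{-4R^2f_0(c_\eps)}+Ce^{-cR\sqrt{f_0(c_\eps)}} .
\]
Since $c_\eps$ does not depend on $R$, this is at most $\frac12$ if $R(\eps)$ is large. The induction is complete.

Thus \eqref{4.8} holds everywhere, and iterating it gives \eqref{4.7}. The argument in Step 1 now applies to any $t\le\tau(x)$ and proves the last claim.
\end{proof}

\section{Proof of Theorem \ref{T.2.1}(i)}\label{S5}

From now on, $\tau$ is the arrival time \eqref{4.5} for $\eps=\frac12$ and $R:=R(\frac12)$. We let $c_*:=c_{1/2}$, $c_0:=1/(5R)$, and $R_\eps:=\max\{R(\eps),R\}$.

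Assume \eqref{2.4}. Theorem \ref{T.4.4}, used with $\eps$ and $R_\eps$, shows that $B_{2R_\eps}(x_0)$ is burnt at some time not exceeding $t_0+5R_\eps^2$. Hence $\tau(x_0)\le t_0+5R_\eps^2$, and \eqref{4.7} gives
\beq\label{5.1}
t-\tau(x)\ge S-10R_\eps^2 .
\eeq
So it suffices to prove estimates in terms of $t-\tau(x)$.

We first show that the gas stays warm after the flame has passed:
\beq\label{5.2}
T(t,x)\ge c_*\qquad\text{whenever }t\ge\tau(x)+6R^2 .
\eeq
The function $\tilde\tau(x):=\inf_y\,[\tau(y)+5R|x-y|]$ is non-negative and Lipschitz, and $\tau-5R^2\le\tilde\tau\le\tau$ by \eqref{4.7}. Let $U:=(c_*-T)_+$. This is a bounded weak sub-solution of $U_t=\nabla\cdot(A\nabla U)$. By \eqref{4.6} it vanishes where $6R^2\le t-\tilde\tau(x)\le20R^2$. Hence $U\chi_{\{t>\tilde\tau(x)+10R^2\}}$ is also a bounded weak sub-solution, since it locally equals either $U$ or $0$. It vanishes for $t\le10R^2$, so it vanishes identically by the maximum principle. This proves \eqref{5.2}.

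Now let $s:=t-\tau(x)\ge44R^2$. By \eqref{4.7} and \eqref{5.2} we have $T\ge c_*$ on $[t-\frac s2,t]\times B_{s/(20R)}(x)$. Lemma \ref{L.3.2} therefore gives
\beq\label{5.3}
Y(t,x)\le Ce^{-c(t-\tau(x))}.
\eeq
After increasing $C$ this holds for all $t$, because $Y\le1$. Together with \eqref{5.1}, it proves (i). \qed

\section{Proof of Theorem \ref{T.2.1}(ii)}\label{S6}

In this section $C$ may also depend on $K$. Fix $(t,x)$ with $\tau:=\tau(x)<\infty$ and with $s:=t-\tau$ large. Let $h:=s^{3/4}$, and fix $M'\ge1$ with $b(1+1/M')\le b_0$. We split $[0,t]$ into its intersections with
\[
J_1:=(-\infty,\tau-M's],\quad J_2:=(\tau-M's,\tau-h),\quad J_3:=[\tau-h,\tau+h],\quad J_4:=(\tau+h,t].
\]
Let
\[
N_i:=\int_{J_i\times\bbR^d}g_b(t-t',x-y)\,d\nu(t',y).
\]
We will show that $N_1,N_2,N_4$ are small, and that the fuel burnt during $J_3$ is almost uniformly distributed, with density $1$.

{\bf The interval $J_1$.} Here $g_b(t-t',\cdot)\le g_{b_0}(\tau-t',\cdot)$. The point $(\tau,x)$ is $R$-fresh, so Lemma \ref{L.4.3} gives
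\beq\label{6.1}
N_1\le C(\log s)^{-\sigma}.
\eeq

{\bf The interval $J_2$.} We may assume $\tau>h$. Let $\varrho:=\sqrt h/2$, let $|z-x|\le s^{2/3}$, and let $x_i$ run over the points of $\varrho\bbZ^d$ within distance $(1+\sqrt{dM'})\sqrt s$ of $z$. For large $s$, Lemma \ref{L.4.2} provides points
\[
(t_i,y_i)\in[\tau-\tfrac h2,\tau-\tfrac h4]\times B_{2\varrho}(x_i)\qquad\text{with}\qquad T(t_i,y_i)<\delta(\varrho).
\]
Let $(t',y)\in J_2\times B_{\sqrt s}(z)$. At least $c(\tau-t')^{d/2}\varrho^{-d}$ of the $x_i$ lie within $\sqrt{d(\tau-t')}$ of $y$. For these, $\Gamma_A(t_i,y_i;t',y)\ge c(\tau-t')^{-d/2}$. Hence $\sum_i\varrho^d\,\Gamma_A(t_i,y_i;t',y)\ge c$. Integrating against $\nu$ and using \eqref{3.1}, we get
\[
\nu\big(J_2\times B_{\sqrt s}(z)\big)\le C\sum_i\varrho^d\,T(t_i,y_i)\le Cs^{d/2}\delta(\varrho).
\]
For all other $z$ the left-hand side is at most $Cs^{d/2}$, by Lemma \ref{L.3.1}. Since $s\le t-t'\le(M'+1)s$ on $J_2$, we conclude that
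\beq\label{6.2}
N_2\le C(\log s)^{-1/\gamma}+Ce^{-cs^{1/3}}.
\eeq

{\bf The interval $J_4$.} If $t'\in J_4$ and $|y-x|\le s^{2/3}$, then $t'-\tau(y)\ge h/2$ by \eqref{4.7}. So $Y(t',y)\le Ce^{-ch}$ by \eqref{5.3}. Elsewhere we only use $Y\le1$. This gives
\beq\label{6.3}
N_4\le CKs\big(e^{-ch}+e^{-cs^{1/3}}\big).
\eeq
Estimates \eqref{5.3} and \eqref{6.1}--\eqref{6.3} show that
\[
\eta:=Y(t,x)+N_1+N_2+N_4\le C(\log s)^{-\sigma}.
\]

{\bf The interval $J_3$.} Let $t_2:=\tau+h$, $\varphi_A(y):=\Gamma_A(t,x;t_2,y)$, $\varphi_B(y):=\Gamma_B(t,x;t_2,y)$, and
\[
W(y):=\int_{J_3\times\bbR^d}\Gamma_B(t_2,y;\cdot)\,d\nu .
\]
Then $0\le W\le Z(t_2,\cdot)\le1$. The Chapman-Kolmogorov identity and \eqref{3.1} yield
\[
\int\varphi_B(1-W)\,dy=Y(t,x)+\int_{(J_1\cup J_2\cup J_4)\times\bbR^d}\Gamma_B(t,x;\cdot)\,d\nu\le C\eta .
\]
By \eqref{2.2} there is $\vartheta\in(0,1)$ such that $\varphi_A\le C\varphi_B^\vartheta\,g_{2b}(t-t_2,x-\cdot)^{1-\vartheta}$. H\"older's inequality then gives
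\beq\label{6.4}
0\le1-\int\varphi_AW\,dy=\int\varphi_A(1-W)\,dy\le C\eta^\vartheta .
\eeq
Both kernels have integral $1$ in their first space variable. Therefore
\begin{multline*}
\int_{J_3\times\bbR^d}\Gamma_A(t,x;\cdot)\,d\nu-\int\varphi_AW\,dy\\
=\int_{J_3\times\bbR^d}\int_{\bbR^d}\big[\varphi_A(y)-\varphi_A(y')\big](\Gamma_A-\Gamma_B)(t_2,y;t',y')\,dy\,d\nu(t',y').
\end{multline*}
Here $t_2-t'\le2h$, so \eqref{2.2} and \eqref{2.3} bound the inner integral by $C(h/s)^{\beta/2}g_C(s,x-y')$. By Lemma \ref{L.3.1}, the whole expression is at most $Cs^{-\beta/8}$ in absolute value. Combining this with \eqref{6.4} and \eqref{3.1}, we find
\beq\label{6.5}
|T(t,x)-H(t,x)-1|\le C\eta+C\eta^\vartheta+Cs^{-\beta/8}\le C(\log s)^{-c}
\eeq
for all $s\ge s_0$, where $s_0$ depends only on $d$ and the constants in (H). In view of \eqref{5.1}, this is the first claim in (ii).

It remains to bound $T$ from above. Since $H\le\|T_0\|_\infty$, estimate \eqref{6.5} does this when $t\ge\tau(x)+s_0$. Otherwise let $t_*:=\min\{t,\tau(x)\}$, where $\tau(x)=\infty$ is allowed, and let $r:=\max\{4MR,\sqrt{M's_0}\}$. The point $(t_*,x)$ is $R$-fresh. As for $J_1$, the times before $t_*-r^2$ contribute at most $C$ to $T(t,x)$ in \eqref{3.1}. The remaining times contribute at most $K(r^2+s_0)+1$. This finishes the proof. \qed

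\section{Proof of Theorem \ref{T.1.1}(ii)}\label{S7}

Now $D:=\Le^{-1}>1$ and $\frac1\gamma+\frac1D<1$. We let $f_0(T):=\exp(-T^{-\gamma})$, which is increasing and Lipschitz, say with constant $K$. In this section $C$ may also depend on the initial data.

We will take
\[
f(t,x,T):=f_0(T)+\phi(t,x_1)\min\Big\{1,\frac T{(e^{t\Delta}T_0)(x)}\Big\}
\]
for a suitable $\phi$ with values in $[0,1]$. Every solution satisfies $T\ge e^{t\Delta}T_0>0$ for $t>0$, so it solves \eqref{1.1} with the rate $f_0(T)+\phi$. The function $\phi$ will produce a long series of cold slabs without fuel, which we call {\it walls}. Each of them appears just before the flame can reach it and then holds the flame for a long time.

We need two general inequalities. The heat kernel with diffusivity $1$ is at most $D^{d/2}$ times the one with diffusivity $D$. The Duhamel formulas and $Y\ge0$ therefore give
\beq\label{7.1}
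T(t+s,\cdot)\le e^{s\Delta}T(t,\cdot)+D^{d/2}e^{Ds\Delta}Y(t,\cdot).
\eeq
In particular, $T\le C$. Next, let $V:=\int_0^t(T+DY)\,ds$. Integration in time is a standard device for this system (see \cite{HLV}). We have $\Delta V=T+Y-T_0-Y_0$, so
\[
V_t-\Delta V=(D-1)Y+T_0+Y_0\ge1 .
\]
It follows that
\beq\label{7.2}
\int_0^t(T+DY)(s,x)\,ds\ge t\qquad\text{for all }(t,x).
\eeq

The theorem will follow from repeated use of the next lemma.

\begin{lemma}\label{L.7.1}
Let $t_*\ge1$ and $v>0$, and let $\phi$ be given for $t\le t_*$, with bounded support in $(t,x_1)$. Then there are $t^*\ge t_*/v$, a point $x^*$ with $|x^*|\le vt^*$, and an extension of $\phi$ to $t\le t^*$ with bounded support and values in $[0,1]$, such that $T(t,x^*)\le v$ for all $t\in[t_*,t^*]$.
\end{lemma}

Indeed, start with $\phi=0$ for $t\le1$. Apply the lemma with $v\to0$, each time starting from the previous $t^*$. The first claim in \eqref{1.3} is then clear. For small $v$ we also have
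\[
\int_0^{t^*}T(t,x^*)\,dt\le Ct_*+vt^*\le\frac{t^*}2 ,
\]
so \eqref{7.2} gives $\int_0^{t^*}Y(t,x^*)\,dt\ge t^*/(2D)$. Since $Y\le1$, there is $t\in[t^*/(4D),t^*]$ with $Y(t,x^*)\ge1/(4D)$. As $|x^*|\le4Dvt$, the second claim in \eqref{1.3} follows.

\begin{proof}[Proof of Lemma \ref{L.7.1}]
Fix $p>1/\gamma$ and $q>1$ with $p+q/D<1$. For a large integer $n$ let
\[
\delta:=n^{-p},\qquad\xi:=2\sqrt{q\log n},\qquad\rho:=n^{2n},\qquad\rho_k:=n^k\rho\quad(0\le k\le n),
\]
and
\[
L:=n\rho_n,\qquad S:=\rho^2/n,\qquad\zeta:=\rho_n^{-2}.
\]
Below, $o(1)$ refers to $n\to\infty$, and constants do not depend on $n$. Note that $L/S=n^{2-n}\to0$. Since $p\gamma>1$ and $\log\rho_n=3n\log n$, for each fixed $C'$ and all large $n$ we have
\beq\label{7.3}
f_0(T)\le\zeta T\qquad\text{for }0\le T\le C'\delta .
\eeq

Let $t_j:=t_*+\rho_n^2+1+jS$ and $X_j:=X_0+jL$, with $X_0$ to be chosen. The wall number $j$ will occupy $\{|x_1-X_j|\le\rho\}$ at time $t_j$. It is prepared by $n$ {\it pulses}. For $k=1,\dots,n$, pulse $k$ consists of setting $\phi:=\delta$ on
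\[
[t_j-\rho_k^2-1,\ t_j-\rho_k^2]\times[X_j+\xi\rho_k,\ X_j+(\xi+1)\rho_k].
\]
We do this for $j=0,\dots,J-1$, with $J$ to be chosen, and let $\phi:=0$ at all other points with $t>t_*$. These rectangles are disjoint.

{\it Step 1. The walls contain almost no fuel.} We claim that
\beq\label{7.4}
Y(t_j,x)\le\delta\qquad\text{for }|x_1-X_j|\le\rho\text{ and }0\le j<J .
\eeq
Shift $(t_j,X_j)$ to the origin. Let $s_0:=0$ and $s_k:=-\rho_k^2-1$ for $k\ge1$, and let $m_k$ be the supremum of $Y(s_k,\cdot)$ over $|x_1|\le\sqrt n\rho_k$. Let $\phi_k$ denote pulse $k$, so that $Y_t\le D\Delta Y-\phi_kY$.

We apply the Feynman-Kac formula between the times $s_k$ and $s_{k-1}$, at a point with $|x_1|\le\sqrt n\rho_{k-1}=\rho_k/\sqrt n$. The elapsed time is $(1+o(1))\rho_k^2$. The backward Brownian path ends outside $\{|x_1|\le\sqrt n\rho_k\}$ with probability at most $2e^{-n/(5D)}$. The integral $I$ of $\phi_k$ along the path lies in $[0,1]$, so $e^{-I}\le1-\frac I2$. Its expectation is at least
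\[
c\,\delta\exp\Big(-\frac{(\xi+2)^2}{4D}(1+o(1))\Big)=n^{-p-q/D-o(1)} .
\]
Hence
\[
m_{k-1}\le\big(1-n^{-p-q/D-o(1)}\big)m_k+2e^{-n/(5D)},
\]
uniformly in $k$. Since $m_n\le1$ and $p+q/D<1$, we obtain
\[
m_0\le\exp\big(-n^{1-p-q/D-o(1)}\big)+2ne^{-n/(5D)}\le\delta .
\]
This proves \eqref{7.4}.

{\it Step 2. The pulses produce little heat.} Let $P(t,x_1)$ solve
\[
P_t=P_{x_1x_1}+\zeta P+\phi\quad\text{for }t>t_*,\qquad P(t_*,\cdot)=0 .
\]
We claim that there is $C_1$, independent of $n,J,X_0$, such that
\beq\label{7.5}
P\le C_1\delta\qquad\text{if $t\le t_0$, and if $t\in[t_i,t_{i+1}]$ and $x_1\ge X_i-\rho$ for some $i\ge0$.}
\eeq

First consider a single wall, shifted to the origin, and omit the term $\zeta P$. Each pulse contributes at most $\delta$ at any point. Let $\ell:=\max\{|x_1|,\sqrt{|t|}\}$.
\begin{itemize}
\item Let $\rho_k\ge n\ell$. Pulse $k$ lies at distance at least $(\xi-\frac1n)\rho_k$, and it began at most $(1+o(1))\rho_k^2$ ago. It contributes at most $\delta n^{-q+o(1)}\le\delta/n$.
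\item Let $\rho_k\le\ell/n$. Then pulse $k$ has not begun, or it ended at least $\ell^2$ ago, or it lies at distance at least $\ell/2$. In the last two cases the one-dimensional heat kernel is at most $C/\ell$. So it contributes at most $C\delta\rho_k/\ell$, and these terms form a geometric series.
\item At most two values of $k$ remain.
\end{itemize}
So a single wall contributes at most $C\delta$ everywhere.

Now take a point as in \eqref{7.5}, with $i:=0$ if $t\le t_0$. The pulses of the walls $j\ge i$ began at most $2\rho_n^2$ ago, so the term $\zeta P$ amplifies them by at most $e^2$. At most two of these walls satisfy $|x_1-X_j|\le L/2$. Each of the others contributes at most
\[
e^2n\delta\exp\Big(-\frac{|x_1-X_j|^2}{32\rho_n^2}\Big).
\]
The pulses of the wall $j=i-m$, with $m\ge1$, lie at distance at least $mL/2$ and began at most $2m\rho_n^2$ ago. That wall contributes at most $n\delta\exp(2m-mn^2/32)$. Both series sum to at most $\delta$ for large $n$, which proves \eqref{7.5}.

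{\it Step 3. The time before the first wall.} Let $w:=T-P$. For $t\in[t_*,t_0]$, estimates \eqref{7.3} and \eqref{7.5} give
\[
w_t-\Delta w\le f_0(T)-f_0(P)\le Kw_+ .
\]
We also have $T(t_*,x)\le C'e^{-x_1}$ for some $C'$, because $f_0(T)\le KT$ and both $T_0$ and the earlier part of $\phi$ have bounded supports in $x_1$. So we can choose $X_0>0$, independently of $J$, such that
\beq\label{7.6}
w(t,x)\le\delta e^{-(x_1-X_0+\rho)/\rho}\qquad\text{for }t\in[t_*,t_0]\text{ and }x_1\ge X_0-\rho .
\eeq

{\it Step 4. Each wall holds the flame.} We show by induction on $j\le J$ that
\beq\label{7.7}
w(t_j,x)\le\delta e^{-(x_1-X_j+\rho)/\rho}\qquad\text{for }x_1\ge X_j-\rho .
\eeq
For $j=0$ this is \eqref{7.6}. Assume it for some $j<J$. Then $T(t_j,\cdot)\le(C_1+1)\delta$ on the wall by \eqref{7.5}, and $Y(t_j,\cdot)\le\delta$ there by \eqref{7.4}. Outside the wall both functions are bounded by $C$, and $\rho^2/S=n$. So \eqref{7.1} gives
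\[
T(t,x)\le(C_1+1+D^{d/2})\delta+Ce^{-n/(4D)}\le C_2\delta\qquad\text{for }t\in[t_j,t_{j+1}]\text{ and }x_1=X_j ,
\]
with $C_2:=C_1+2+D^{d/2}$. This holds whatever the flame does behind the wall.

On the set $\{t_j\le t\le t_{j+1},\ x_1\ge X_j\}$ let
\[
\bar w:=C_2\delta\exp\Big(-\frac{x_1-X_j}\rho+\frac{2(t-t_j)}{\rho^2}\Big)\le2C_2\delta\,e^{-(x_1-X_j)/\rho}.
\]
Then $\bar w_t-\Delta\bar w=\rho^{-2}\bar w\ge\zeta\bar w$. By \eqref{7.5} and \eqref{7.3}, the sum $P+\bar w$ is a super-solution of $u_t=\Delta u+f_0(u)+\phi$ on this set. The temperature $T$ is a sub-solution because $Y\le1$, and the two are ordered on the parabolic boundary. Hence $w\le\bar w$ there. This yields \eqref{7.7} for $j+1$, since $2C_2e^{-(L-\rho)/\rho}\le1$.

We have shown in particular that $T\le(C_1+2C_2)\delta$ at $x^*:=(X_J,0,\dots,0)$ for all $t\in[t_*,t_J]$. Choose $n$ so large that $(C_1+2C_2)\delta\le v$ and $L/S<v$. As $J\to\infty$ we have $t_J\to\infty$ and $X_J/t_J\to L/S$. So the lemma holds with $t^*:=t_J$ for any large enough $J$.
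\end{proof}

\end{document}
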